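\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\NN{\mathbb N}
\newcommand\TT{\mathbb T}
\newcommand\A{\mathcal A}
\newcommand\T{\mathcal T}
\newcommand\ep{\varepsilon}
\newcommand\ka{\kappa}
\newcommand\ga{\gamma}
\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\Flag{\operatorname{Flag}^{\operatorname{wt}}_{\mathcal S}(M)}
\newcommand\Ham{\operatorname{Ham}}
\newcommand\GL{\operatorname{GL}}

\begin{document}

\title{Generic coadjoint orbits of the Hamiltonian group cannot be classified}
\author{Claude}
\date{Autonomous unpublished manuscript}
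\maketitle

\begin{abstract}
We show that generic coadjoint orbits of the Hamiltonian group of a closed symplectic manifold of dimension at least four admit no classification by Borel Casimirs, labelled graphs, or other countable structures.
On no nonmeager set of smooth functions do such invariants determine even the topological type of the Hamiltonian flow.
The same holds for weighted nonlinear flags whose largest member has even dimension at least four.
For flags of odd dimension at least three, and for ideal fluids in dimension three, we rule out a generic classification in the presence of a Diophantine torus of vortex lines.
\end{abstract}

\section{Introduction}

This article is concerned with the question whether generic coadjoint orbits of the Hamiltonian group can be classified.
On closed surfaces they can.
Answering a question of Arnold \cite{AKh}, Izosimov, Khesin and Mousavi \cite{IKM} described them by measured Reeb graphs with some additional data.
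In higher dimensions several special families of orbits have been described: weighted isotropic submanifolds \cite{W90,Lee,GBV}, symplectic submanifolds and flags \cite{HV04,HV20}, and the weighted isotropic flags of Haller and Vizman \cite{HV23}.
We prove that no description of this kind extends to generic orbits.

By an invariant we mean a Baire measurable assignment of a countable structure whose isomorphism type is constant on orbits.
This covers countable families of Borel Casimirs, measured Reeb graphs, and countable sets of numbers such as periods or actions of closed orbits.
Let $(M,\om)$ be closed, connected and of dimension at least four, and let $\A$ be a nonmeager subset of $C^\infty(M)$ with the Baire property.
Our main result says that \emph{for every invariant on $\A$ there is a Cantor set of functions in $\A$ which share this invariant, have the same orbit closure, and generate flows no two of which are topologically equivalent} (see Theorem~\ref{T:main}).
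Thus a classification cannot be achieved by discarding a meager set, nor by restricting to a neighborhood of some function, nor by passing to a topological notion of equivalence.

We obtain this as a special case of a result on the manifold $\Flag$ of weighted nonlinear flags from \cite{HV23}, whose points define distributions by
\[
\langle J((N_1,\nu_1),\dotsc,(N_r,\nu_r)),f\rangle=\sum_{i=1}^r\int_{N_i}f\nu_i.
\]
If $\dim N_r\geq4$ is even, classification fails on every nonmeager set of flags (see Theorem~\ref{T:even}).
If $\dim N_r\geq3$ is odd, it fails on every nonmeager set of flags carrying a Diophantine torus, and these flags fill a set with nonempty interior.
The latter argument also applies to the volume preserving diffeomorphism group of a $3$-manifold, that is, to the three-dimensional version of Arnold's question (see Theorem~\ref{T:odd}).
Casimirs for this group have been constructed from KAM tori in \cite{KKP} and from other dynamical quantities in \cite{CCT}.
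No countable family of Borel Casimirs is complete, even generically.

The closest earlier results are the anti-classification theorems for smooth systems by Foreman and Gorodetski \cite{FG}, Kunde \cite{Ku}, Peng \cite{Pe} and Goncharuk \cite{Go}.
They use specially constructed families, and do not decide what happens once a meager set is discarded; see \cite{B+} for related questions.
A generic statement in ergodic theory is due to Foreman and Weiss \cite{FW}.
Like them we rely on Hjorth's turbulence theorem \cite{Hj}.
We combine it with the Anosov--Katok idea \cite{AK} of conjugating by symmetries of successive approximations.
Our approximations are integrable near a KAM torus, and such tori are found near an extremum of the Hamiltonian, as in the work of Markus and Meyer \cite{MM}.
The main geometric step is to find symmetries that wind a cylinder of closed orbits so often that no homeomorphism near the identity can have the same effect.

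\section{Invariants and invariant tori}

In this section we fix notation, formulate a general obstruction to classification, and collect the facts about invariant tori needed to verify it.
Smallness of perturbations always refers to the $C^\infty$ topology.

\subsection{Weighted nonlinear flags}

Let $(M,\om)$ be a symplectic manifold, and let $\mathcal S=(S_1,\dotsc,S_r)$ consist of closed manifolds of dimensions $k_1<\dots<k_r\leq\dim M$.
A point $z$ of $\Flag$ consists of submanifolds $N_1\subseteq\dots\subseteq N_r$ of $M$ with $N_i\cong S_i$, and nowhere vanishing densities $\nu_i$ on $N_i$.
These points form a Fr\'echet manifold \cite[Section~2.2]{HV23}, whose topology is Polish. We assume it to be nonempty.
We abbreviate
\[
N=N_r,\qquad\nu=\nu_r,\qquad\si=\om|_N,
\]
and put $N_0=\emptyset$.
The map $J$ is equivariant and injective \cite[Lemma~2.5]{HV23}.
For $k_r<\dim M$ it therefore identifies the $\Ham_c(M)$ orbits of flags with coadjoint orbits.

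For a compact set $K\subseteq M$, let $G_K$ be the space of smooth functions on $[0,1]\times M$ supported in $[0,1]\times K$, with the product corresponding to composition of Hamiltonian isotopies.
This is a Polish group.
It acts continuously on $\Flag$ through time one maps.
Our sign convention is $i_{X_F}\om=dF$.

\begin{lemma}\label{L:ext}
Let $Y$ be a vector field on $N$ with $i_Y\si=df$.
Then $Y=X_F|_N$ for a function $F$ on $M$ supported in any prescribed neighborhood of the supports of $f$ and $Y$.
\end{lemma}

\begin{proof}
We argue as in \cite[Proposition~3.1]{HV23}.
Extend $f$ to a function $F_1$.
Along $N$, the form $i_Y\om-dF_1$ annihilates $TN$.
Using a tubular neighborhood, we write it as the differential along $N$ of a function $F_2$ vanishing on $N$, and put $F=F_1+F_2$.
\end{proof}

\subsection{Fragile symmetries}

A \emph{countable structure} is a structure on the set $\NN$ for a fixed countable relational language.
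These structures form a Polish space.

\begin{definition}
Let a group act on a Polish space $X$, and let $\A\subseteq X$ have the Baire property.
An \emph{invariant} on $\A$ is a Baire measurable map from $\A$ to countable structures which takes isomorphic values at points of the same orbit.
\end{definition}

A point of a Polish space is encoded by the basic open sets containing it.
Hence Borel Casimirs with values in Polish spaces are invariants, and so are countable graphs with labels in Polish spaces, assigned in a Borel way.
Countably many invariants can be combined into one.

Suppose a Polish group $G$ acts continuously on $X$.
To treat coarser equivalence relations, we fix a continuous homomorphism from $G$ to a Polish group $\Gamma$, a Borel action of $\Gamma$ on a standard Borel space, and a $G$ equivariant Borel map $\rho$ from $X$ to that space.
We say that $\ga\in\Gamma$ \emph{conjugates} $z$ to $z'$ if $\ga\rho(z)=\rho(z')$.

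\begin{definition}\label{D:frag}
A nonempty open set $O\subseteq X$ has \emph{fragile symmetries} if there are an identity neighborhood $V\subseteq\Gamma$ and a set $R$ comeager in $O$ such that the following exist for all $z$ in a dense subset of $O$:
\begin{enumerate}[(a)]
\item a continuous path $\ka_t$, $0\leq t\leq1$, in the stabilizer $G_z$, from the identity to an element $\ka$;
\item an open set $U\subseteq X$ with $z\in\overline U$, such that for $y\in U\cap R$ no element of $V$ conjugates $y$ to $\ka y$.
\end{enumerate}
\end{definition}

This property is inherited by nonempty open subsets.
The next result is proved in the Appendix.

\begin{theorem}\label{T:crit}
Suppose $O$ has fragile symmetries, and let $c$ be an invariant on a comeager subset $\A$ of $O$.
Then $\A$ contains a Cantor set whose points have isomorphic values of $c$, have the same $G$ orbit closure, and are pairwise not conjugate by elements of $\Gamma$.
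\end{theorem}

\subsection{Twist tubes}

Let $H$ be a function on a symplectic manifold of dimension $2n\geq4$, and let $\TT^n=\RR^n/\ZZ^n$.
A \emph{Diophantine torus} is an invariant Lagrangian $n$-torus on which the flow is smoothly conjugate to a linear flow with Diophantine frequency vector.
A \emph{twist tube} is an open set with coordinates $(\theta,I)\in\TT^n\times B$, where $B\subseteq\RR^n$ is a ball, in which the symplectic form is $\sum d\theta_j\wedge dI_j$ and $H=h(I)$ satisfies
\begin{equation}\label{E:twist}
\det\begin{pmatrix}D^2h&\nabla h\\ \nabla h^T&0\end{pmatrix}\neq0.
\end{equation}
Condition \eqref{E:twist} means that the direction of $\nabla h$ defines a local diffeomorphism from each level of $h$ to $\RR P^{n-1}$.
Hence Diophantine tori are dense in a twist tube, and so are tori filled by closed orbits.
We freely shrink $B$, translate $I$, and change coordinates by $\GL(n,\ZZ)$.

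\begin{lemma}\label{L:approx}
Let $T$ be a point of local extremum, or a Diophantine torus, of $H$.
An arbitrarily small perturbation of $H$, supported in a given neighborhood of $T$, has a twist tube in this neighborhood.
If $T$ is a torus, we may arrange that $T=\{I=0\}$, with unchanged energy and frequency.
\end{lemma}

\begin{proof}
Fix $s\in\NN$.
At an extremum, we first make the Hessian definite with rationally independent frequencies.
Birkhoff's normal form \cite[Appendix~7]{Ar} gives Darboux coordinates $x$ with $H=h(I)+O(|x|^{s+1})$, where $h$ is a polynomial in the standard actions.
Multiply the remainder by a bump function $\chi(x/\ep)$ and subtract it from $H$.
This perturbation tends to zero in $C^s$ as $\ep\to0$, and the result equals $h(I)$ near $T$.
Action-angle coordinates exist wherever all actions are positive.

Near a Diophantine torus with frequency $\alpha$, Weinstein's neighborhood theorem gives coordinates with $H=E+\alpha\cdot I+O(|I|^2)$.
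The equation $\alpha\cdot\partial_\theta F=P-\int P\,d\theta$ has a smooth solution for every smooth $P$.
Using time one maps of such functions $F$, homogeneous in $I$ of degrees $2,\dotsc,s$, we achieve $H=h(I)+O(|I|^{s+1})$.
We remove the remainder as before.

In both cases, adding a small multiple of $|I-I^*|^2$, suitably cut off, ensures \eqref{E:twist} near a given point $I^*$ with $\nabla h(I^*)\neq0$.
\end{proof}

We will use the isoenergetic KAM theorem for smooth Hamiltonians, see \cite[Appendix~8]{Ar} and \cite{Bo,BH}.
It is usually stated for a fixed symplectic form.
Moser's method \cite{Mo} reduces the following version to that case.

\begin{theorem}\label{T:KAM}
Consider a twist tube with $\nabla h(0)$ Diophantine.
Let $H'$ be sufficiently close to $h$, and let the symplectic form be changed by a sufficiently small exact form.
Then the level $H'=h(0)$ contains a Diophantine torus, which tends to $\{I=0\}$ in $C^1$ as the perturbation tends to zero.
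\end{theorem}

Write $\theta=(\theta_1,\theta')$ and $I=(I_1,I')$, and put
\[
w(\theta')=\sum_{j=2}^n(1-\cos2\pi\theta_j).
\]
A closed orbit is \emph{nondegenerate} if $1$ is not an eigenvalue of its linearized return map on the energy level.

\begin{lemma}\label{L:pend}
Suppose $\partial_{I'}h(I^*)=0$ at a point of a twist tube.
For small $\ep>0$, the circle $\{\theta'=0,\ I=I^*\}$ is a nondegenerate closed orbit of $h+\ep w$, of energy $h(I^*)$.
The bound on $\ep$ is locally uniform in $I^*$.
\end{lemma}

\begin{proof}
By \eqref{E:twist}, $\partial_1h(I^*)\neq0$ and $A=\partial^2_{I'}h(I^*)$ is invertible.
The circle is an orbit whose period does not depend on $\ep$.
The transverse linearized equation is $\dot\theta'=AI'$, $\dot I'=-4\pi^2\ep\theta'$.
Its eigenvalues are nonzero and of order $\sqrt\ep$.
\end{proof}

\section{Coadjoint orbits of the Hamiltonian group}\label{S:even}

In this section $X=\Flag$ and $k_r=2n\geq4$.
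We attach a Hamiltonian flow to each flag, and show that no invariant determines its topological type on a nonmeager set.

\subsection{The flow of a weighted flag}

For $z\in X$, let $P_z\subseteq N$ be the open set on which $\si$ is nondegenerate, and define
\[
H_z\colon P_z\to\RR,\qquad H_z=\nu/|\si^n|.
\]
Since $N$ is compact and $\nu$ has no zeros, $H_z$ is proper.
Its Hamiltonian vector field $X_z$ has a complete flow, whose orbits we call the \emph{orbits of the flow of $z$}.
Every small compactly supported perturbation of $H_z$ is realized by a small perturbation of $\nu$.

Two flags $z$ and $z'$ are \emph{topologically equivalent} if a homeomorphism of $M$ maps $P_z$ onto $P_{z'}$ and flow orbits onto flow orbits.
It need not respect time or energy.
Flags in the same $\Ham_c(M)$ orbit are topologically equivalent.

Let $\Gamma$ be the homeomorphism group of $M$, with the compact-open topology.
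It acts on the standard Borel space of closed subsets of $C([0,1],M)$.
Let $\rho(z)$ be the closure of the set of paths that lie in a single orbit of the flow of $z$.
The map $\rho$ is equivariant, and topologically equivalent flags are conjugate.

\begin{lemma}\label{L:paths}
The map $\rho$ is Borel.
A Jordan curve which belongs to $\rho(z)$, lies in $P_z$, and avoids the zeros of $X_z$ is a closed orbit.
\end{lemma}

\begin{proof}
An orbit meets a flow box in countably many plaques.
A path within one orbit therefore stays in one plaque as long as it stays in the box, and the same holds for uniform limits of such paths.
This gives the second assertion.
It also shows that a path within one orbit is a continuously reparametrized flow line, and thus can be approximated by such paths for nearby flags.
Hence the set of $z$ for which $\rho(z)$ meets a given open set is open.
\end{proof}

\subsection{Nonexistence of complete invariants}

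\begin{proposition}\label{P:even}
Every nonempty open subset of $X$ contains an open set $O$ with fragile symmetries for the action of $G_K$, for some compact $K\subseteq M$.
\end{proposition}

The proof occupies Sections~\ref{SS:count} and~\ref{SS:wind}.
We first draw the consequences.

\begin{theorem}\label{T:even}
Suppose $k_r\geq4$ is even.
Let $\A\subseteq\Flag$ be a nonmeager set with the Baire property, and let $c$ be an invariant on $\A$ for the action of $\Ham_c(M)$.
Then $\A$ contains a Cantor set of flags which have isomorphic values of $c$, have the same orbit closure, and are pairwise not topologically equivalent.
\end{theorem}

\begin{proof}
The set $\A$ is comeager in some nonempty open set.
Apply Proposition~\ref{P:even} and Theorem~\ref{T:crit}.
\end{proof}

\begin{theorem}\label{T:main}
Let $(M,\om)$ be a closed connected symplectic manifold of dimension at least four.
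Let $\A\subseteq C^\infty(M)$ be a nonmeager set with the Baire property, and let $c$ be an invariant on $\A$ for the action of $\Ham(M)$.
Then $\A$ contains a Cantor set of functions which have isomorphic values of $c$ and the same orbit closure, and whose Hamiltonian flows are pairwise not topologically equivalent.
\end{theorem}

\begin{proof}
After adding a constant, we may assume that the positive functions in $\A$ form a nonmeager set.
For $\mathcal S=(M)$, the map $H\mapsto z=(M,H|\om^n|)$ identifies the positive functions with an invariant open subset of $\Flag$, and $H_z=H$.
So Theorem~\ref{T:even} applies.
\end{proof}

The mean value is constant on orbit closures.
Hence the theorem also holds for functions of mean zero, which constitute the smooth dual of the Lie algebra of $\Ham(M)$.

\begin{corollary}
In either theorem, no countable family of Borel Casimirs separates the orbits that meet $\A$, and some of these orbits are not locally closed.
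\end{corollary}

\begin{proof}
For the second assertion, note that two locally closed orbits with the same closure are open and dense in it, and so coincide.
\end{proof}

\begin{remark}
Theorem~\ref{T:main} fails on surfaces by \cite{IKM}.
The isotropic flags of \cite{HV23} form a nowhere dense subset of $\Flag$ when $k_r\geq2$, while for $k_r\leq1$ all flags are isotropic.
We do not treat the case $k_r=2$.
\end{remark}

\subsection{Counting closed orbits}\label{SS:count}

We begin the proof of Proposition~\ref{P:even} by choosing $K$, $O$ and $V$.
The set $R$ will be all of $O$.

Take a flag in the given open set.
Moving $N$ slightly, we may assume $P_z\neq\emptyset$.
The proper function $H_z$ has a local extremum, which we move off the nowhere dense set $N_{r-1}$ by composing $H_z$ with a diffeomorphism near the identity.
Lemma~\ref{L:approx} now yields a flag $z_0$ in the given open set with a twist tube disjoint from $N_{r-1}$.
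Let $T_0$ be a Diophantine torus in this tube.

Fix a Riemannian metric on $M$, a thin compact tubular neighborhood $K$ of $T_0$ in $M$, and a smooth map $\vartheta_1\colon K\to\RR/\ZZ$ that increases strictly along the flow on $T_0$.
Let $K_\delta$ be the open $\delta$-neighborhood of $T_0$.
Choose $\delta>0$ below the injectivity radius on $K$, with $\overline{K_{2\delta}}$ in the interior of $K$, and put
\[
V=\{\ga\in\Gamma:d(\ga^{-1}p,p)<\delta\text{ for all }p\in\overline{K_\delta}\}.
\]
By compactness and Theorem~\ref{T:KAM}, there are a constant $C$ and an open neighborhood $O$ of $z_0$, within the given open set, such that every $y\in O$ has the following properties:
\begin{enumerate}[(i)]
\item $K$ misses $N_{r-1}$, the set $N\cap K$ lies in $P_y$, and on it $|X_y|\leq C$ and $d\vartheta_1(X_y)\geq1/C$;
\item $H_y$ has a Diophantine torus in $K_\delta$ whose inclusion into $K$ is a homotopy equivalence.
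\end{enumerate}

Starting from an arbitrary point of $O$, we now construct, by arbitrarily small perturbations of the weight, a flag $z$ as required in Definition~\ref{D:frag}.
By (ii) and Lemma~\ref{L:approx}, we may assume that there is a twist tube in $K_\delta$ whose inclusion into $K$ is a homotopy equivalence.
Center it at a torus filled by closed orbits, and change coordinates so that $\partial_{I'}h(0)=0$ and $\partial_1h(0)>0$.
By \eqref{E:twist} there is a small box
\[
Q=\{|I_1|\leq3\ell,\ |I'|\leq\ell'\}
\]
on which $\partial_1h>0$ and in which the zero set of $\partial_{I'}h$ is a curve $I(u)=(u,I'(u))$, $|u|\leq3\ell$, with $|I'(u)|<\ell'$.
Let $b(I)$ be a bump function in the tube which equals $1$ near $Q$, and put $\mathcal N=\TT^n\times Q$.

Let $v\in H_1(K;\ZZ)$ be the class of the $\theta_1$-circle.
A \emph{$v$-orbit} of $y\in O$ is a closed orbit in $K$ of class $v$.
By (i), its period is at most $\tau=C\int_vd\vartheta_1$.
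Since $v$ is primitive, every sequence of $v$-orbits of flags converging in $O$ has a subsequence converging to a $v$-orbit of the limit.

As the tube is homotopy equivalent to $K$, there is a smooth map $\vartheta\colon K\to\RR/\ZZ$ which agrees with $\theta_2$ over the support of $b$.
Along a $v$-orbit $c$, the map $\vartheta$ lifts to a real function, with oscillation at most
\[
L=C\tau\sup|d\vartheta|.
\]
Let $m(c)\in\RR/\ZZ$ be the time average of this lift.
We call a $v$-orbit \emph{off-center} if $m(c)\in[\frac18,\frac38]$.
For a function $g\geq0$ of one variable, let $H_g$ be the Hamiltonian obtained by adding $b(I)g(I_1)w(\theta')$ in the tube.

\begin{lemma}\label{L:off}
If $g$ is small, every off-center $v$-orbit of $H_g$ that meets $\mathcal N$ lies on a torus $I=I(u)$ with $g(u)=0$.
\end{lemma}

\begin{proof}
We have $\dot I=O(\sup g)$, and the period is at most $\tau$.
So the orbit stays in the region $b=1$, where $I_1$ is constant and
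\[
\dot\theta'=\partial_{I'}h(I),\qquad\dot I_j=-2\pi g(I_1)\sin2\pi\theta_j\quad(j\geq2).
\]
The mean of $\dot\theta'$ vanishes because the orbit has class $v$, and its oscillation is $O(\sup g)$.
Thus $\theta'$ has oscillation $O(\sup g)$.
If $g(I_1)>0$, periodicity of $I_2$ forces $\sin2\pi\theta_2$ to vanish somewhere.
Then $m$ is close to $0$ or $\frac12$, and the orbit is not off-center.
If $g(I_1)=0$, then $I\in Q$ is constant and $\partial_{I'}h(I)=0$.
\end{proof}

Fix a small $g\geq0$ whose zero set is $[-2\ell,2\ell]$.
Let $b_1(I)$ be a bump function supported in the interior of $Q$ and equal to $1$ near the arc $I([-2\ell,2\ell])$.

\begin{lemma}\label{L:count}
There are an arbitrarily small function $e$, compactly supported off $\mathcal N$, a value $m_0\in\RR/\ZZ$, and an integer $Z$ with the following property.
For all small $\ep>0$, the flag $z_\ep$ with Hamiltonian $H_g+e+\ep b_1w$ has an open neighborhood $U_\ep\subseteq O$ in which every flag has at most $Z$ $v$-orbits with $m=m_0$.
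\end{lemma}

The point is that $Z$ does not depend on $\ep$.

\begin{proof}
By Lemma~\ref{L:off}, the off-center $v$-orbits of $H_g$ form two compact families.
The orbits in the first family $A$ lie on the tori $I=I(u)$, $|u|\leq2\ell$, in the interior of $\mathcal N$.
Those in the second family $A'$ miss $\mathcal N$.

Near a closed orbit choose coordinates $(E,x)\in\RR\times\RR^{2n-2}$ on a transversal, with $E$ the energy, and write the return map as $(E,x)\mapsto(E,\Pi_E(x))$.
Call the orbit \emph{regular} if $(E,x)\mapsto\Pi_E(x)-x$ is a submersion at it.
The nearby closed orbits of nearby period then form a smooth curve, which depends smoothly on the flag.

We make the orbits near $A'$ regular by the usual perturbation in flow boxes \cite{Ro}.
Take a small symplectic flow box $(t,E,x)$ around a piece of an orbit in $A'$, disjoint from $\mathcal N$ and crossed only once by that orbit.
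Adding to the Hamiltonian a linear function of $x$, times a bump function, translates the transit map through the box in any desired direction, to first order.
By compactness of $A'$, there is thus a finite dimensional space of perturbations $e$, supported off $\mathcal N$, such that $(e,E,x)\mapsto\Pi_E(x)-x$ is a submersion for small $e$ on a fixed neighborhood of $A'$.
We take this neighborhood so small that its loops miss $\mathcal N$.
By Sard's theorem, there are arbitrarily small $e$ for which all closed orbits of $H_g+e$ in this neighborhood are regular.

If $e$ and $\ep$ are small, compactness shows that every off-center $v$-orbit of $z_\ep$ is close to $A$ or to $A'$.
Near the orbits in $A$ the Hamiltonian of $z_\ep$ equals $H_{g+\ep}$, so Lemma~\ref{L:off} excludes the first possibility.
Near the orbits in $A'$ it equals $H_g+e$.
Hence the off-center $v$-orbits of $z_\ep$ are regular and independent of $\ep$.

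Let $m_0\in(\frac18,\frac38)$ be a regular value of $m$ on the curves of closed orbits of $H_g+e$ near $A'$.
The $v$-orbits of $z_\ep$ with $m=m_0$ form a compact discrete set; let $Z$ be their number.
For $y$ close to $z_\ep$, every $v$-orbit with $m=m_0$ is close to one of these.
By the implicit function theorem there is at most one close to each.
\end{proof}

\subsection{Winding a cylinder of closed orbits}\label{SS:wind}

\begin{proof}[Proof of Proposition~\ref{P:even}]
Let $z$ be the flag with Hamiltonian $H_g+e$.
The flags obtained in this way are dense in $O$, and $z_\ep\to z$ as $\ep\to0$.
Put $L'=\delta\sup|d\vartheta|$, and choose a smooth function $\eta$ with
\[
\eta(-\ell)=0,\qquad\eta(\ell)=Z+2L+2L'+3.
\]
Let $f(I)$ be supported in the interior of $Q\cap\{|I_1|\leq2\ell\}$ and equal to $\eta(I_1)I_2$ near the arc $I([-\ell,\ell])$.
Near the support of $f$ we have $H_z=h(I)$.
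So the flow
\[
(\theta,I)\mapsto(\theta+t\nabla f(I),I)
\]
preserves $\si$ and $H_z$, hence $\nu$, and it does not move $N_{r-1}$.
By Lemma~\ref{L:ext} it extends to a Hamiltonian flow $\ka_t$ on $M$ supported in $K_\delta$.
This is a path in the stabilizer of $z$ in $G_K$.
Put $\ka=\ka_1$.

By Lemma~\ref{L:pend}, the circles
\[
c_u=\{\theta'=0,\ I=I(u)\},\qquad|u|\leq\ell,
\]
are nondegenerate closed orbits of $z_\ep$ for small $\ep>0$.
Their energies $h(I(u))$ are distinct, and $\vartheta=\eta(u)$ on $\ka(c_u)$.
After shrinking $U_\ep$, every $y\in U_\ep$ therefore has a continuous family of distinct closed orbits $c_u(y)$ such that $\ka(c_u(y))$ lies in $K_\delta$, has class $v$, and satisfies
\begin{equation}\label{E:eta}
\operatorname{dist}\bigl(\vartheta,\eta(u)\bigr)<\tfrac14\quad\text{on }\ka(c_u(y)).
\end{equation}
Let $U$ be the union of the sets $U_\ep$ for small $\ep>0$.
Then $z\in\overline U$.

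Suppose $y\in U$, and suppose $\ga\in V$ conjugates $y$ to $\ka y$.
The curves $\ka(c_u(y))$ are closed orbits of $\ka y$.
Hence the distinct Jordan curves
\[
c'_u=\ga^{-1}\ka(c_u(y))\subseteq K_{2\delta}
\]
belong to $\rho(y)$.
In particular they lie on the submanifold $N$ of $y$, and by (i) and Lemma~\ref{L:paths} they are closed orbits of $y$.
Short geodesics provide a homotopy in $K$ from $\ka(c_u(y))$ to $c'_u$.
Since $\vartheta_1$ increases along the flow, the class of $c'_u$ with its flow orientation is $v$ rather than $-v$.

Choose $p_u\in c_u(y)$ depending continuously on $u$, and put $p'_u=\ga^{-1}\ka(p_u)$.
The period of $c'_u$ is the time in which $\vartheta_1$ increases by $\int_vd\vartheta_1$ along the orbit of $p'_u$.
Thus the period, and with it $m(c'_u)$, is continuous in $u$.
By \eqref{E:eta}, $\vartheta(\ka p_u)$ has a continuous real lift within $\frac14$ of $\eta(u)$.
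Following the short geodesics, we get a continuous lift of $\vartheta(p'_u)$ within $L'$ of that one.
Following the orbits, we get a continuous lift of $m(c'_u)$ within a further distance $L$.

As $u$ runs from $-\ell$ to $\ell$, this last lift increases by more than $Z+2$.
So $y$ has more than $Z$ $v$-orbits with $m=m_0$, contrary to Lemma~\ref{L:count}.
\end{proof}

\section{Flags of odd dimension and ideal fluids}

In odd dimensions there is no energy parameter, and nondegenerate closed orbits do not come in cylinders.
We use three closed orbits with related rotation numbers instead, and obtain a result for $C^1$ conjugacy.

\subsection{Vortex lines}

We treat two situations together.
\begin{enumerate}
\item[(F)] $X=\Flag$ with $k_r=2n-1\geq3$, acted on by $\Ham_c(M)$.
\item[(E)] $M$ is a closed connected $3$-manifold with a volume form $\mu$, and $X=\Omega^1(M)/d\Omega^0(M)$ carries the coadjoint action of the identity component of the volume preserving diffeomorphism group \cite{AKh}.
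For $z=[\alpha]$ we put $n=2$, $N=M$, $N_{r-1}=\emptyset$, $\si=d\alpha$ and $\nu=|\mu|$.
\end{enumerate}
Using a local orientation, the equation
\[
i_W\nu=\si^{n-1}
\]
defines a vector field $W=W_z$ on $N$, up to sign.
In case (E) it is the vorticity.
We call its orbits \emph{vortex lines}.
Let $\T\subseteq X$ be the set of $z$ for which $N\setminus N_{r-1}$ contains a $\si$-isotropic invariant $n$-torus on which $W$ is smoothly conjugate to a Diophantine linear flow.
In dimension three the isotropy condition is automatic.

\begin{theorem}\label{T:odd}
The set $\T$ is nonempty, and its interior is dense in it.
Let $\A\subseteq\T$ be nonmeager in $X$ and have the Baire property, and let $c$ be an invariant on $\A$.
Then $\A$ contains a Cantor set of points with isomorphic values of $c$ and the same orbit closure, no two of whose fields $\pm W$ are related by a $C^1$ diffeomorphism of $M$.
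\end{theorem}

Here we take for $\Gamma$ the group of $C^1$ diffeomorphisms of $M$, with the compact-open $C^1$ topology, and let
\[
\rho(z)=\{\pm W_z(p):p\in N\},
\]
a compact subset of $TM$ depending continuously on $z$.
In case (F) we use $G=G_K$, working locally among flags contained in the interior of a compact set $K$.
In case (E) we put $K=M$ and let $G$ be the Polish group of smooth volume preserving isotopies.

Let $R$ be the set of points of $X$ for which distinct nondegenerate closed vortex lines have distinct minimal periods.

\begin{lemma}\label{L:real}
\begin{enumerate}[(a)]
\item Let $z\in X$, let $\beta$ be a small $1$-form on $N$, and let $\nu'$ be close to $\nu$, with the same total volume in case (E).
Then $(\si+d\beta,\nu')$ is the pullback of the pair of a point near $z$ along an embedding near the inclusion.
\item The set $R$ is comeager.
\end{enumerate}
\end{lemma}

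\begin{proof}
In case (F), extend $\beta$ to a small compactly supported form on $M$.
Moser's method gives a diffeomorphism $\phi$ near the identity with $\phi^*\om=\om+d\beta$.
Replace $\nu$ by $\nu'$ and apply $\phi$ to the flag.
In case (E), choose $\phi$ near the identity with $\phi_*\nu'=|\mu|$, and take $\phi_*[\alpha+\beta]$.
This proves (a).

Nondegenerate closed vortex lines have unique local continuations.
By second countability, all pairs of distinct such lines belong to countably many continuous families, each parametrized by an open subset of $X$.
In each family, equality of the two periods is a closed condition.
It has empty interior, because by (a) we can change one period, and not the other, by rescaling $\nu$ near one of the lines.
\end{proof}

In case (E), the total volume can always be restored by changing $\nu'$ away from the region of interest.
We will do so without further mention.

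\subsection{Three closed vortex lines}

\begin{proof}[Proof of Theorem~\ref{T:odd}]
We first show $\T\neq\emptyset$.
In case (E), take an embedded $\TT^2\times(-\ep,\ep)$ on which $\mu=d\theta_1\wedge d\theta_2\wedge dt$, and let $\alpha=t(a_1d\theta_1+a_2d\theta_2)$ near $t=0$, with $(a_1,a_2)$ Diophantine.
In case (F), perturb $N$ so that $\si$ has rank $2n-2$ at a point off $N_{r-1}$.
Near this point $N$ is a hypersurface in a symplectic submanifold.
In a Darboux chart of the latter, form the connected sum of $N$ with a small ellipsoid with Diophantine frequencies, along a neck that misses one of its invariant tori.
For a suitable weight, the resulting flag lies in $\T$.

Let $D$ be the set of $z$ for which an open part of $N\setminus N_{r-1}$, with $\si$ and $\pm W$, is isomorphic to the level $h=0$ of a twist tube, where $h(0)=0$ and $\nabla h(0)$ is Diophantine.

We claim that $D$ is dense in $\T$.
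Near a torus $T$ as in the definition of $\T$, choose a $1$-form $\lambda$ with $\lambda(W)=1$.
The form $\si+d(t\lambda)$ is symplectic near $T\times\{0\}$ in $N\times\RR$.
The Hamiltonian $H=t$ generates $\pm W$ on its zero level, and $T$ is a Diophantine torus for it.
A small compactly supported perturbation of $H$ has a zero level which is a graph over the old one.
It thus replaces $\si$ by some $\si+d\beta$, and its Hamiltonian vector field determines a new density $\nu'$.
By Lemma~\ref{L:real}(a), the perturbation is realized by a nearby point of $X$.
The claim now follows from Lemma~\ref{L:approx}.

Conversely, let $y$ be close to $z\in D$.
Pulled back to the level $h=0$, its $2$-form is $\si+d\beta$ with $\beta$ small.
Extend $\beta$ to the tube and add $d\beta$ to the symplectic form.
For a suitable small function $u$, the Hamiltonian $e^uh$ then generates $\pm W_y$ on its zero level.
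Theorem~\ref{T:KAM} gives $y\in\T$.
Hence $D$ lies in the interior of $\T$, which is therefore dense in $\T$.

By Theorem~\ref{T:crit}, it remains to verify (a) and (b) of Definition~\ref{D:frag} at each $z\in D$.
We use the set $R$ above, and the identity neighborhood $V$ of all $\ga\in\Gamma$ that are $2$-Lipschitz on $K$ for a fixed Riemannian metric.

On a small compact neighborhood $\Sigma$ of $0$ in $\{h=0\}$, the map
\[
\varrho=(\partial_2h,\dotsc,\partial_nh)/\partial_1h
\]
is bi-Lipschitz onto a cube in $\RR^{n-1}$, and the embedding of $\TT^n\times\Sigma$ into $M$ is bi-Lipschitz.
The constants $C_1,C_2$ below depend only on these two maps.
Choose fractions $p_0/q_0$ and $p_1/q_1$ with $p_1q_0-p_0q_1=1$ and $q_0,q_1>0$, and put $p_2=p_0+p_1$ and $q_2=q_0+q_1$.
We can do this with $q_0$ arbitrarily large and so that, for fixed rational numbers $\varrho_3,\dotsc,\varrho_n$, there are interior points $I^0,I^1,I^2$ of $\Sigma$ with
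\[
\varrho(I^j)=(p_j/q_j,\varrho_3,\dotsc,\varrho_n).
\]
Put $\xi_j=(-p_j,q_j,0,\dotsc,0)\in\ZZ^n$.
Then $\xi_2=\xi_0+\xi_1$, and since $|p_j/q_j-p_0/q_0|=1/(q_0q_j)$ for $j=1,2$,
\begin{equation}\label{E:farey}
|\xi_j|\,|I^j-I^0|\leq C_1/q_0\qquad(j=1,2).
\end{equation}
The vortex line $c_j$ through $(0,I^j)$ is closed, and $\xi_j\cdot\theta=0$ on it.

Let $f(I)$ be supported near $I^2$, away from $I^0$ and $I^1$, with $\xi_2\cdot\nabla f(I^2)=\frac12$.
Its Hamiltonian vector field restricts to a field $Y$ on $N$ with $i_Y\si=df$ and $L_Y\nu=0$.
In case (E) the flow of $Y$ fixes $[\alpha]$, since $L_Y\alpha$ is exact.
In case (F) it extends, by Lemma~\ref{L:ext}, to a Hamiltonian flow fixing the flag.
Let $\ka_t$ be this flow, and $\ka=\ka_1$.

For small $\zeta>0$, let $U$ be the open set of all $y$ having nondegenerate closed vortex lines $c_j(y)$ at Hausdorff distance less than $\zeta$ from $c_j$, for $j=0,1,2$.
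Apply Lemma~\ref{L:pend} near each $I^j$, in suitable $\GL(n,\ZZ)$ coordinates and with bump functions of disjoint supports.
Together with Lemma~\ref{L:real}(a), this shows $z\in\overline U$.

Suppose $\ga\in V$ conjugates $y\in U\cap R$ to $\ka y$.
The $C^1$ diffeomorphism $\ka^{-1}\ga$ preserves $\pm W_y$, hence periods and nondegeneracy of closed vortex lines.
As $y\in R$, it preserves each $c_j(y)$, that is, $\ga(c_j(y))=\ka(c_j(y))$.
Choose $x_j\in c_j(y)$ within $\zeta$ of $(0,I^j)$.
Then $\ga(x_j)$ is within $O(\zeta)$ of a point $(\phi_j,I^j)$ of $\ka(c_j)$, and in $\RR/\ZZ$
\[
\xi_0\cdot\phi_0=0,\qquad\xi_1\cdot\phi_1=0,\qquad\xi_2\cdot\phi_2=\tfrac12.
\]
Using $\xi_2=\xi_0+\xi_1$, we obtain
\begin{equation}\label{E:half}
\tfrac12=\xi_2\cdot(\phi_2-\phi_0)-\xi_1\cdot(\phi_1-\phi_0).
\end{equation}
On the other hand, $\ga\in V$ gives $\operatorname{dist}(\phi_j,\phi_0)\leq C_2|I^j-I^0|+O(\zeta)$.
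By \eqref{E:farey}, the right hand side of \eqref{E:half} is within $2C_1C_2/q_0+O(\zeta)$ of zero.
This is a contradiction if we choose first $q_0$ large, then $f$, and then $\zeta$ small.
\end{proof}

\begin{remark}
In contrast to Theorem~\ref{T:even}, we do not claim that $\T$ is dense in $X$.
Theorem~\ref{T:odd} excludes a classification on a comeager subset of $X$, but says nothing about local classifications away from $\overline\T$, for instance near an Anosov vorticity field.
\end{remark}

\appendix

\section{Actions with fragile symmetries}

We prove Theorem~\ref{T:crit}, using standard facts of descriptive set theory from \cite{Ke} and the following form of Hjorth's turbulence theorem \cite[Chapter~3]{Hj}.
The space $\RR^\NN$ carries the product topology, and $c_0$ denotes the subgroup of sequences tending to zero.

\begin{theorem}[\cite{Hj}]\label{T:Hj}
Let $F$ be a Baire measurable map from $\RR^\NN$ to countable structures with $F(x)\cong F(y)$ whenever $x-y\in c_0$.
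Then $F$ is constant up to isomorphism on a comeager set.
\end{theorem}

The conclusion also holds for a Borel map $F$ that is defined, and satisfies the hypothesis, only on a dense $G_\delta$ set $A$.
Indeed, the Jankov--von Neumann theorem selects, in a Baire measurable way, a point of $A\cap(x+c_0)$ for each $x\in A+c_0$.
Composing $F$ with this selection, and extending by a constant, gives a map to which the theorem applies.

\begin{lemma}\label{L:Phi}
Suppose $O$ has fragile symmetries, and let $C$ be comeager in $O$.
There is a continuous map $\Phi\colon\RR^\NN\to O$ such that:
\begin{enumerate}[(a)]
\item $\Phi(x)$ and $\Phi(y)$ lie in the same $G$ orbit if $x-y\in c_0$;
\item $\Phi^{-1}(C)$ is comeager;
\item for each $z\in X$, the set of $x$ such that $\Phi(x)$ is conjugate to $z$ is meager.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ and $R$ be as in Definition~\ref{D:frag}.
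We may assume $C\subseteq R$ and $C=\bigcap C_i$, where the sets $C_i$ are decreasing, open, and dense in $O$.
Fix complete metrics $d$ on $X$ and $G$.
Let $a^1,a^2,\dotsc\in\RR^\NN$ be a sequence with $a^i_j=0$ for $j\geq i$, in which each finitely supported rational sequence occurs infinitely often.

We construct nonempty open sets $O=O_0\supseteq O_1\supseteq\cdots$, numbers $\lambda_i>0$, and continuous maps $\phi_i\colon\RR\to G$ with compact image and $\phi_i(0)=1$.
Writing $\psi_0=1$ and
\[
\psi_i(x)=\phi_1(x_1)\cdots\phi_i(x_i),\qquad
\hat\ka_i=\psi_{i-1}(a^i)\,\phi_i(\lambda_i)\,\psi_{i-1}(a^i)^{-1},
\]
we require:
\begin{enumerate}[(1)]
\item $\phi_i(t)\overline{O_i}\subseteq O_{i-1}$ for all $t$, and $\operatorname{diam}(\psi_i(x)O_i)\leq2^{-i}$ for all $x$;
\item $d\bigl(\psi_i(y)\psi_i(x)^{-1},\psi_{i-1}(y)\psi_{i-1}(x)^{-1}\bigr)\leq2^{-i}$ whenever $|x_i-y_i|\leq1$;
\item $\psi_i(a^j)O_i\subseteq C_i$ for $j\leq i$;
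\item for $y\in R\cap\psi_{i-1}(a^i)O_i$, no element of $V$ conjugates $y$ to $\hat\ka_iy$.
\end{enumerate}

At step $i$, put $\psi=\psi_{i-1}(a^i)$.
By (1), the open set $\psi O_{i-1}$ lies in $O$.
It thus contains a point $z$ with $\ka_t$ and $U$ as in Definition~\ref{D:frag}.
Extend $\ka_t$ by constants to all real $t$, and set
\[
\phi_i(t)=\psi^{-1}\ka_{t/\lambda_i}\psi,
\]
so that $\hat\ka_i=\ka$.
Since $\psi_{i-1}$ has compact image, uniform continuity gives (2) for large $\lambda_i$.
Every $\phi_i(t)$ fixes $\psi^{-1}z\in O_{i-1}$.
By compactness, (1) holds for a small open neighborhood $O'$ of this point in place of $O_i$.
The set $O'\cap\psi^{-1}U$ is nonempty, and each $\psi_i(a^j)^{-1}C_i$ is dense in $O'$.
Hence
\[
O_i=O'\cap\psi^{-1}U\cap\bigcap_{j\leq i}\psi_i(a^j)^{-1}C_i
\]
is a nonempty open set satisfying (1), (3) and (4).

By (1), the nested sets $\psi_i(x)O_i$ have exactly one common point $\Phi(x)$.
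For any $z_i\in O_i$, the maps $x\mapsto\psi_i(x)z_i$ converge uniformly to $\Phi$, so $\Phi$ is continuous.
If $x-y\in c_0$, then by (2) the elements $\psi_i(y)\psi_i(x)^{-1}$ converge in $G$, and their limit maps $\Phi(x)$ to $\Phi(y)$.
This proves (a).
By (3), the $G_\delta$ set $\Phi^{-1}(C)$ contains all $a^j$, which proves (b).

For (c), choose an open identity neighborhood $W\subseteq\Gamma$ with $WWW^{-1}\subseteq V$, and cover $\Gamma$ by countably many sets $W\ga_j$.
The set $A_j$ of all $x$ such that an element of $W\ga_j$ conjugates $z$ to $\Phi(x)$ is analytic, and so has the Baire property.
Suppose it is not meager.
Then it is comeager in a nonempty basic open set $B$.
Choose $i$ with $a^i\in B$, so large that $B$ does not restrict the $i$th coordinate.

For $x\in B$, let $x'\in B$ be obtained by adding $\lambda_i$ to the $i$th coordinate.
Then
\[
\Phi(x')=k(x)\Phi(x),\qquad k(x)=\psi_i(x')\psi_i(x)^{-1}.
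\]
The map $k$ is continuous, $k(a^i)=\hat\ka_i$, and $\Phi(a^i)\in\psi_{i-1}(a^i)O_i$.
Since $x\mapsto x'$ is a homeomorphism of $B$, we can find $x$ near $a^i$ with
\[
x,x'\in A_j,\qquad\Phi(x)\in R\cap\psi_{i-1}(a^i)O_i,\qquad\hat\ka_ik(x)^{-1}\in W.
\]
An element of $WW^{-1}$ conjugates $\Phi(x)$ to $\Phi(x')$.
Hence an element of $WWW^{-1}\subseteq V$ conjugates $\Phi(x)$ to $\hat\ka_i\Phi(x)$, contradicting (4).
So every $A_j$ is meager, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
Choose a $G_\delta$ set $C\subseteq\A$, dense in $O$, on which $c$ is continuous, and let $\Phi$ be as in Lemma~\ref{L:Phi}.
By (a), (b) and Theorem~\ref{T:Hj}, the map $c\circ\Phi$ is constant up to isomorphism on a comeager set $A\subseteq\Phi^{-1}(C)$.
The set of pairs $(x,y)$ with $\Phi(x)$ conjugate to $\Phi(y)$ is analytic.
By (c) and the Kuratowski--Ulam theorem it is meager.
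Mycielski's theorem \cite[Theorem~19.1]{Ke} yields a Cantor set in $A$ containing no such pair of distinct points.
Its image under $\Phi$ is a Cantor set of pairwise nonconjugate points of $\A$ with isomorphic values of $c$.
Finally, every coset of $c_0$ is dense in $\RR^\NN$.
By (a) and continuity, all points $\Phi(x)$ have the same orbit closure.
\end{proof}

\end{document}
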